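\documentclass[a4paper,11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rem}[thrm]{Remark}

\newcommand{\m}{^{-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\bet}{\beta_1^{(2)}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\RG}{RG}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}

\begin{document}

\begin{center}
{\bf\Large Partial actions and the cost of locally indicable groups}
\end{center}
\begin{center}
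Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

{\small
\begin{abstract}
We prove that $\cost(G)=1+\bet(G)$ for every non-trivial countable locally indicable group $G$, which answers Gaboriau's question for this class. The equality extends to infinite finitely generated groups which are locally indicable-by-amenable. We also show that the absolute rank gradient of an infinite finitely generated virtually RFRS group is its first $\ell^2$-Betti number.
\end{abstract}
}

\section*{Introduction}

In~\cite{Levitt} G.~Levitt attached to a measure preserving equivalence relation a number, its cost, which tells how many partial bijections, counted by the measures of their domains, are needed to generate it. D.~Gaboriau developed this notion in~\cite{G1}, where the cost of a countable group $G$ is defined as the infimum of the costs of its free actions. In~\cite{G2} he proved that $\cost(G)\ge 1+\bet(G)$ for infinite $G$, and asked whether equality always holds. The difficulty is to produce actual generators from a dimension count.

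Equality is known for treeable groups and for groups of cost one~\cite{G1,G2}. The latter include the infinite Kazhdan groups, by a theorem of T.~Hutchcroft and G.~Pete~\cite{HP}, and the infinite finitely generated RFRS groups with $\bet=0$, by D.~Kielak's virtual fibering theorem~\cite{Kielak}. Recently A.~Poulin and K.~Wr\'obel~\cite{PW} obtained the equality for one-relator groups, and M.~Donoso-Echenique and E.~Silva~\cite{DS} treated few-relator random groups. Since the cost may depend on the action~\cite{OpenAI}, it is natural to look for an action built for the purpose, as is done in~\cite{HP} and~\cite{PW}.

Our point of view has a parallel in the theory of partial actions. M.~Dokuchaev and M.~Khrypchenko~\cite{DK} defined a cohomology whose cochains take values in ideals determined by the idempotents of a partial action. They computed it from a bar resolution in which every generator lies over such an idempotent. We also cut a resolution down by idempotents, although no theorem of~\cite{DK} is needed. A graphing is a partial action of a free group, and its cost is the total measure of the idempotents attached to the generators. It generates the orbit relation as soon as the cut-down complex is exact in degree zero. Thus one has to generate the augmentation ideal over idempotents whose total measure is close to its von Neumann dimension, which is $1+\bet(G)$.

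We do this for all locally indicable groups, that is, groups in which every non-trivial finitely generated subgroup maps onto $\bbZ$. Neither a finiteness condition nor any information about the relators is assumed. More precisely, any generating set contains $1+\bet(G)$ elements which generate the orbit relation of a suitable free action, once the other generators are allowed on sets of arbitrarily small total measure (Theorem~\ref{thrm-main}).

The proof starts from results of A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez~\cite{JL} and of J.~Gr\"ater~\cite{Grater}. They imply that $1+\bet(G)$ generators are enough if infinite series with well-ordered support are admitted as coefficients. The new step is that all well-ordered subsets of $G$ can be cut into finite pieces by a single set of small measure, so that the series can be truncated. Two ideas here have predecessors. The passage from $\ell^2$-homology to series, and from series to generation, is the scheme of~\cite{Kielak}, where Novikov rings are used. Rewriting edges until the process stops on a small set is the method of~\cite{PW}, which is the work closest to ours.

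Section~\ref{sec-notions} fixes the terminology and states the results we quote. In Section~\ref{sec-paths} we show that an infinite path in a well-ordered set is unbounded with respect to a character of some finitely generated subgroup (Proposition~\ref{prop-escape}). In Section~\ref{sec-series} we construct an action which blocks all such paths, and carry out the truncation for an arbitrary module (Theorem~\ref{thrm-truncation}). The cost is computed in Section~\ref{sec-cost}, first for locally indicable groups and then for their extensions by amenable groups (Theorem~\ref{thrm-amenable}). This covers, among others, all infinite finitely generated Coxeter groups and all infinite cubulated hyperbolic groups (Corollary~\ref{cor-examples}). Section~\ref{sec-gradient} gives an application to the number of generators of subgroups of finite index (Theorem~\ref{thrm-gradient}).

We do not settle Gaboriau's question for arbitrary groups, since both the series and their truncation rely on an order. Nor do we claim that all free actions of the groups considered have the same cost.

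\section{The notions}\label{sec-notions}

All groups are countable. An {\it action} of $G$ is a Borel action on a standard probability space $(X,\mu)$ which preserves $\mu$. It is {\it free} if almost every point has trivial stabilizer.

Let $\Sigma$ be a generating set of $G$, and $\Phi=(X_s)_{s\in\Sigma}$ a family of Borel subsets of $X$. Restricting $s$ to $X_s$, we get a partial bijection $\theta_s:X_s\to sX_s$. Composing these maps and their inverses along reduced words, we get a partial action $\theta$ of the free group on $\Sigma$. In the language of~\cite{DK}, this makes the multiplicative monoid $L^\infty(X)$ a unital partial module, whose idempotents are the indicators of the domains.

\begin{defn}\label{defn-cost}
Put $\cost(\Phi)=\sum_{s\in\Sigma}\mu(X_s)$. The family $\Phi$ is a {\it graphing} if the $\theta$-orbit of almost every point coincides with its $G$-orbit. The {\it cost of the action} is the infimum of $\cost(\Phi)$ over all $\Sigma$ and all graphings $\Phi$. The {\it cost of $G$} is the infimum of the costs of its free actions.
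\end{defn}

By~\cite[Corollaire 3.23]{G2}, every free action of an infinite group $G$ satisfies
\begin{equation}\label{eq-gaboriau}
\cost(G\curvearrowright X)\ge 1+\bet(G).
\end{equation}

We regard $(s,g)\in\Sigma\times G$ as the edge from $g$ to $sg$ in the Cayley graph. Let $C_1$ be the $\bbQ$-vector space spanned by the edges. With $(s,g)h=(s,gh)$, it is a free right $\bbQ G$-module on the elements $(s,1)$. The map $\partial(s,g)=sg-g$ sends $C_1$ onto the augmentation ideal $I$ of $\bbQ G$. Its kernel will be denoted by $Z_1$.

\begin{defn}\label{defn-partial-chains}
The space of {\it partial chains} of $\Phi$ at $x\in X$ is
\[
C_1(\Phi,x)=\spn_\bbQ\{(s,g)\mid gx\in X_s\}.
\]
\end{defn}

Observe that for all $h\in G$
\begin{equation}\label{eq-translate}
C_1(\Phi,x)h\m=C_1(\Phi,hx).
\end{equation}

\begin{lem}\label{lem-graphing}
If $(s,1)\in Z_1+C_1(\Phi,x)$ for all $s\in\Sigma$ and $x\in X$, then $\Phi$ is a graphing.
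\end{lem}
\begin{proof}
We have $s-1=\partial c$ with $c\in C_1(\Phi,x)$. Let $V\subseteq G$ be the component of $1$ in the graph formed by the edges $(t,g)$ with $gx\in X_t$. The functional on $\bbQ G$ which adds the coefficients over $V$ vanishes on the boundary of each such edge. Hence it vanishes on $s-1$, and $s\in V$. So $sx$ lies in the $\theta$-orbit of $x$, for all $s$ and $x$.
\end{proof}

For a right $\bbQ G$-module $M$, we write $\dim_GM$ for the von Neumann dimension of $M\otimes_{\bbQ G}\cN(G)$, where $\cN(G)$ is the group von Neumann algebra (see~\cite[Chapter 6]{Luck}). The same symbol is used for the dimension of a Hilbert $G$-module. If $\cE$ is free of finite rank $n$ and $Z\subseteq\cE$ is a submodule, then
\begin{equation}\label{eq-closure}
\dim_G(\cE/Z)=n-\dim_G\overline Z,
\end{equation}
where $\overline Z$ is the closed complex span of $Z$ in $\ell^2(G)^n$. For infinite $G$ one has $\beta_0^{(2)}(G)=0$. So the exact sequence
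\[
0\to H_1(G,\cN(G))\to I\otimes_{\bbQ G}\cN(G)\to\cN(G)\to H_0(G,\cN(G))\to 0
\]
gives
\begin{equation}\label{eq-dim-I}
\dim_G(C_1/Z_1)=\dim_GI=1+\bet(G).
\end{equation}

Let now $<$ be a linear order on $G$ which is invariant under left multiplication. The convex subgroups form a chain, closed under unions and intersections, and their left cosets are convex subsets. A {\it convex jump} is a pair $C'\subsetneq C$ of convex subgroups with no convex subgroup strictly between them. The order is {\it Conradian} if, for each convex jump, $C'$ is normal in $C$ and $C/C'$ embeds in $(\bbR,+)$ as an ordered group. A group has a Conradian order if and only if it is locally indicable (see~\cite{Conrad}, \cite{Brodskii} and~\cite{RR}).

Denote by $\bbQ((G))$ the space of formal series $\sum_{g\in G}c(g)g$ with rational coefficients whose support is well-ordered. Left translates and finite unions of well-ordered sets are well-ordered, so left multiplication makes $\bbQ((G))$ a left $\bbQ G$-module. Let $\cD(G)$ be the division closure of $\bbQ G$ in the algebra of operators affiliated with $\cN(G)$.

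\begin{thrm}[\cite{JL}, \cite{Grater}]\label{thrm-quoted}
Let $G$ be a group with a Conradian order. Then
\begin{enumerate}[(i)]
\item $\cD(G)$ is a division ring, and for every right $\bbQ G$-module $M$ the dimension of $M\otimes_{\bbQ G}\cD(G)$ over $\cD(G)$ equals $\dim_GM$;
\item the action of $\bbQ G$ on $\bbQ((G))$ extends to a left $\cD(G)$-module structure.
\end{enumerate}
\end{thrm}

\noindent Item (i) is the strong Atiyah conjecture for locally indicable groups, proved in~\cite{JL}, combined with the dimension theory of~\cite[Chapter 8]{Luck}. It is also proved in~\cite{JL} that $\cD(G)$ is a Hughes-free division ring of fractions of $\bbQ G$. By~\cite[Theorem 8.1 and Corollary 8.3]{Grater}, such a ring is isomorphic over $\bbQ G$ to the rational closure of $\bbQ G$ in the endomorphism ring of $\bbQ((G))$. This is (ii).

\section{Paths in well-ordered subsets of a locally indicable group}\label{sec-paths}

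We begin with a fact about isometries. Let $F$ be a finite set of bijective isometries of a metric space $(\Omega,d)$, closed under inverses. A subset $A\subseteq\Omega$ is {\it $F$-connected} if any two of its points are joined by a finite sequence in $A$, each term of which is the image of the preceding one under an element of $F$.

A compact set $K$ is {\it scattered} if each of its non-empty closed subsets has an isolated point. Let $K'$ be the set of accumulation points of $K$, and $K^{(\beta)}$ the iterated Cantor--Bendixson derivatives. If $K$ is non-empty, compact and scattered, then there is a largest ordinal $\alpha=\rk K$ with $K^{(\alpha)}\ne\emptyset$, and $K^{(\alpha)}$ is finite.

\begin{lem}\label{lem-scattered}
Every $F$-connected subset of a compact scattered set $K\subseteq\Omega$ is finite.
\end{lem}
\begin{proof}
Suppose not. Choose an infinite $F$-connected set $A\subseteq K$ whose closure has the least possible rank $\alpha$, and replace $K$ by this closure. Then $\alpha\ge1$, and $T=K^{(\alpha)}$ is finite. Let $\lambda$ be the least ordinal such that $K^{(\lambda)}$ has no infinite $F$-connected subset. Clearly $0<\lambda\le\alpha$.

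Let $P$ be the union of those $F$-components of $K^{(\lambda)}$ which meet $T$. It is a finite set containing $T$. The finite set $P^*=FP\setminus P$ is disjoint from
\[
K^{(\lambda)}=\bigcap_{\beta<\lambda}(K^{(\beta)})'.
\]
So there is $\beta<\lambda$ such that no point of $P^*$ is an accumulation point of $K^{(\beta)}$. Take $\delta>0$ with the following properties:
\begin{enumerate}[(i)]
\item distinct points of $P$ are at distance greater than $2\delta$;
\item $d(y,p)\notin(0,\delta)$ for all $y\in K^{(\beta)}$ and $p\in P^*$.
\end{enumerate}

Since $\beta<\lambda$, there is an infinite $F$-connected set $A_1\subseteq K^{(\beta)}$. By the minimality of $\alpha$, the $\alpha$-th derivative of its closure is non-empty. This derivative is contained in $T$, so $A_1$ accumulates at some $t\in T$. Choose $a\in A_1$ such that $r=d(a,t)$ lies in $(0,\delta)$.

Suppose that $y\in A_1$ and $p\in P$ satisfy $d(y,p)=r$, and let $f\in F$ be such that $fy\in A_1$. Then $d(fy,fp)=r$, so $fp\notin P^*$ by (ii). Hence $fp\in P$. Starting from $a$ and using connectedness, we see that every point of $A_1$ is at distance exactly $r$ from some point of $P$. By (i), no point of $A_1$ is then at distance less than $r$ from $t$. This contradicts the choice of $t$.
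\end{proof}

For the rest of the section, $G$ is a group with a Conradian order.

\begin{defn}\label{defn-admissible}
A pair $(H,\chi)$ is {\it admissible} if $H\le G$ is finitely generated, $\chi:H\to\bbZ$ is an epimorphism, and there is a convex jump $C'\subsetneq C$ such that $H\le C$ and $\chi(H\cap C')=0$.
\end{defn}

\begin{defn}\label{defn-path}
A {\it path} in $G$ is a sequence $(g_n)_{n\ge0}$ of pairwise distinct elements whose quotients $g_{n+1}g_n\m$ lie in a finite set. The path {\it escapes along} $(H,\chi)$ if there are a finite set $E\subseteq G$, an element $g\in G$ and elements $h_n\in H$ such that
\begin{enumerate}[(i)]
\item $g_n\in Eh_ng$ for all $n$;
\item the integers $\chi(h_n)$ are unbounded, while the differences $\chi(h_{n+1})-\chi(h_n)$ are bounded.
\end{enumerate}
\end{defn}

A path is not required to be monotone with respect to the order.

\begin{prop}\label{prop-escape}
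Every path contained in a well-ordered subset of $G$ escapes along some admissible pair.
\end{prop}
\begin{proof}
Let $\cC$ be the set of convex subgroups $C$ for which there are only finitely many cosets $g_nC$. It contains $G$. Let $C_*$ be the intersection of its members. We first prove that $C_*\in\cC$.

Assume the contrary. Since $G$ is countable and $\cC$ is a chain, there is a sequence $G=C_0\ge C_1\ge\dots$ in $\cC$ with intersection $C_*$. Let $\Omega=\varprojlim G/C_k$. Define the distance between two distinct points of $\Omega$ to be $2^{-k}$, where $k$ is the first coordinate in which they differ. Then $G$ acts on $\Omega$ by isometries through left multiplication, and $G/C_*$ embeds in $\Omega$.

The image $A$ of the path in $\Omega$ is infinite, because $C_*\notin\cC$. It is $F$-connected, where $F$ consists of the quotients $g_{n+1}g_n\m$ and their inverses. Its closure $K$ is compact, because $A$ has finite image in every $G/C_k$.

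We claim that $K$ is scattered. Otherwise it has a non-empty closed subset $L$ without isolated points. Call a coset of $C_k$ occupied if it is the $k$-th coordinate of a point of $L$. An occupied coset contains a term of the path, since $L\subseteq K$. It also contains two distinct occupied cosets of some $C_l$, $l>k$, since $L$ has no isolated points. These two cosets are convex, so one of them lies entirely below the other. Select a term of the path in the upper one, and repeat the argument inside the lower one. Starting from $C_0$, we obtain an infinite strictly decreasing sequence of terms of the path, which is impossible. Thus $K$ is scattered, and this contradicts Lemma~\ref{lem-scattered}. So $C_*\in\cC$.

We may now write $g_n=e_nc_n$, where $c_n\in C_*$ and the $e_n$ lie in a finite set $E$. In particular, $C_*\ne1$. Put $g=c_0$ and $h_n=c_nc_0\m$. The elements
\[
h_{n+1}h_n\m=e_{n+1}\m(g_{n+1}g_n\m)e_n
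\]
lie in a finite set. They generate a subgroup $H\le C_*$ which contains every $h_n$. Any convex subgroup containing $H$ and $c_0$ contains all the $c_n$, and so belongs to $\cC$. Hence $C_*$ is the smallest convex subgroup containing a certain finite set. As the convex subgroups form a chain, it is the smallest one containing a single element $c\ne1$. Let $C'$ be the union of the convex subgroups which do not contain $c$. Then $C'\subsetneq C_*$ is a convex jump.

Since $C'\notin\cC$, the $c_n$ have infinitely many images in the torsion-free abelian group $C_*/C'$. Therefore the $h_n$ have infinitely many images in $HC'/C'$, which is free abelian of finite rank. Some coordinate function on this group is unbounded on them, and it defines the required epimorphism $\chi:H\to\bbZ$.
\end{proof}

\section{Formal series and partial generation of modules}\label{sec-series}

\begin{defn}\label{defn-adapted}
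Let $G$ be a group with a Conradian order. An action of $G$ on $(X,\mu)$ is {\it adapted} to the order if, for every admissible pair $(H,\chi)$ and every $m\ge1$, there is a Borel map $\rho:X\to\bbZ/m\bbZ$ such that
\begin{equation}\label{eq-rho}
\rho(hx)=\rho(x)+\chi(h)\qquad(h\in H,\ x\in X).
\end{equation}
\end{defn}

Since $\chi$ is surjective and $\mu$ is invariant, each fiber of $\rho$ has measure $1/m$.

\begin{lem}\label{lem-adapted}
Every group $G$ has a free action such that a map $\rho$ satisfying~\eqref{eq-rho} exists for every finitely generated $H\le G$, every epimorphism $\chi:H\to\bbZ$ and every $m\ge1$. The restriction of this action to a locally indicable subgroup is adapted to each Conradian order of that subgroup.
\end{lem}
\begin{proof}
For a triple $(H,\chi,m)$ consider the co-induced space
\[
Y=\{u:G\to\bbZ/m\bbZ\mid u(hg)=u(g)+\chi(h)\mbox{ for all }h\in H,\ g\in G\},
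\]
with the action $(\gamma u)(g)=u(g\gamma)$. The compact group $(\bbZ/m\bbZ)^{H\backslash G}$ acts simply transitively on $Y$ by addition, and the action of $G$ normalizes it. So the Haar probability measure of $Y$ is $G$-invariant. The map $\rho(u)=u(1)$ satisfies~\eqref{eq-rho}. There are countably many triples. Take the product of all the spaces $Y$ and of the Bernoulli shift $[0,1]^G$, the last factor ensuring freeness.
\end{proof}

\begin{prop}\label{prop-barrier}
Let $G$ be a group with a Conradian order and an adapted action on $(X,\mu)$, and let $\e>0$. There is a Borel set $S\subseteq X$ with $\mu(S)<\e$ and the following property. For every $x\in X$ and every path $(g_n)$ contained in a well-ordered subset of $G$, some $g_nx$ lies in $S$.
\end{prop}
\begin{proof}
Enumerate as $(H_i,\chi_i,E_i,L_i)$, $i\ge1$, all quadruples consisting of an admissible pair, a finite subset of $G$ and a positive integer. Choose $m_i>2^i|E_i|L_i/\e$, and let $\rho_i:X\to\bbZ/m_i\bbZ$ satisfy~\eqref{eq-rho} for $(H_i,\chi_i)$. Put
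\[
S=\bigcup_iE_i\,\rho_i\m(\{0,1,\dots,L_i-1\}).
\]
Then $\mu(S)\le\sum_i|E_i|L_i/m_i<\e$.

Let $x$ and $(g_n)$ be given. By Proposition~\ref{prop-escape}, there are an index $i$ and elements $g\in G$, $h_n\in H_i$ such that $g_n\in E_ih_ng$, and the sequence $\chi_i(h_n)$ is unbounded with increments of absolute value at most $L_i$. Such a sequence meets every block of $L_i$ consecutive integers which lies far enough out on a side where it is unbounded. Hence, for some $n$,
\[
\rho_i(h_ngx)=\rho_i(gx)+\chi_i(h_n)\in\{0,1,\dots,L_i-1\}.
\]
Then $g_nx\in S$.
\end{proof}

We can now replace generation over $\cD(G)$ by generation with finite sums. The price is a finite number of additional generators, which are used only over a set of small measure.

\begin{thrm}\label{thrm-truncation}
Let $G$ be a group with a Conradian order and an adapted action on $(X,\mu)$. Let $\cE$ be a free right $\bbQ G$-module with basis $J$, and $Z\subseteq\cE$ a submodule. Suppose that the image of $B\subseteq J$ spans $(\cE/Z)\otimes_{\bbQ G}\cD(G)$ over $\cD(G)$. Then for each $j\in J$ there is a finite set $J_0\subseteq J$ with the following property. For every $\e>0$ there is a Borel set $U\subseteq X$ with $\mu(U)<\e$, such that for all $x\in X$
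\begin{equation}\label{eq-truncation}
j\in Z+\spn_\bbQ\{bg\mid b\in B,\ g\in G\}+\spn_\bbQ\{ig\mid i\in J_0,\ g\in G,\ gx\in U\}.
\end{equation}
\end{thrm}
\begin{proof}
We may assume that $j\notin B$. By hypothesis, in $\cE\otimes_{\bbQ G}\cD(G)$ there is an equality of finite sums
\[
j=\sum_{b\in B}b\,d'_b+\sum_{k=1}^rz_kd_k,\qquad z_k\in Z,\quad d'_b,d_k\in\cD(G).
\]
Choose a finite set $J_0\ni j$ such that $z_k=\sum_{i\in J_0}i\,a_{ik}$ for all $k$, with $a_{ik}\in\bbQ G$. Comparing coordinates, we get $\sum_ka_{ik}d_k=\delta_{ij}$ for $i\in J_0\setminus B$. By Theorem~\ref{thrm-quoted}(ii), we can apply both sides to the series $1\in\bbQ((G))$. The series $c_k=d_k\cdot1$ then satisfy $\sum_ka_{ik}c_k=\delta_{ij}$.

Let $P\subseteq G$ be a non-empty finite set containing the supports of all the $a_{ik}$. In terms of coefficients, the last equality says that
\begin{equation}\label{eq-coefficients}
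\sum_{k=1}^r\sum_{p\in P}a_{ik}(p)\,c_k(p\m h)=\delta_{ij}\delta_{h,1}\qquad(i\in J_0\setminus B,\ h\in G).
\end{equation}
The union $W$ of the supports of $c_1,\dots,c_r$ is well-ordered. Take $S$ as in Proposition~\ref{prop-barrier} with $\mu(S)<\e/|P|$, and put $U=PS$.

Fix $x\in X$. If $x\in U$, then $j$ itself belongs to the last summand of~\eqref{eq-truncation}. So suppose that $x\notin U$. Make
\[
W_x=\{g\in W\mid gx\notin S\}
\]
into a graph by joining distinct elements $g,g'$ whenever $g'g\m\in P\m P$. This graph is locally finite. By the choice of $S$, it contains no infinite path without repetitions. By K\"onig's lemma, its components are finite. Hence the union $W_0$ of the components which meet $P\m$ is finite. Let $c'_k\in\bbQ G$ be the restriction of $c_k$ to $W_0$, and put
\[
z=\sum_{k=1}^rz_kc'_k\in Z.
\]

Let $i\in J_0\setminus B$, and let $h\in G$ be such that $hx\notin U$. The coefficient of $ih$ in $z$ is the left-hand side of~\eqref{eq-coefficients} with $c'_k$ in place of $c_k$. Since $hx\notin PS$, we have $p\m hx\notin S$ for all $p\in P$. So $W\cap P\m h$ is contained in $W_x$, and any two of its elements are adjacent. There are two possibilities.
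\begin{enumerate}[(a)]
\item The set $W\cap P\m h$ is contained in $W_0$, which is always the case for $h=1$. Then $c'_k$ and $c_k$ agree on $P\m h$, and the coefficient is $\delta_{ij}\delta_{h,1}$ by~\eqref{eq-coefficients}.
\item The set $W\cap P\m h$ is non-empty and disjoint from $W_0$. Then $h\ne1$, all the $c'_k$ vanish on $P\m h$, and the coefficient is $0$.
\end{enumerate}
In both cases $ih$ has the same coefficient in $z$ as in $j$. Therefore $j-z$ is a linear combination of elements $bh$ with $b\in B$ and of elements $ih$ with $i\in J_0$ and $hx\in U$. This proves~\eqref{eq-truncation}.
\end{proof}

\section{Cost and the first \texorpdfstring{$\ell^2$}{l2}-Betti number}\label{sec-cost}

\begin{thrm}\label{thrm-main}
Let $G\ne1$ be a group with a Conradian order and an adapted action on $(X,\mu)$, and let $\Sigma$ be a generating set of $G$. There is a subset $B\subseteq\Sigma$ with $|B|=1+\bet(G)$, such that for every $\e>0$ the action has a graphing $(X_s)_{s\in\Sigma}$ satisfying
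\[
X_b=X\quad(b\in B),\qquad\sum_{s\in\Sigma\setminus B}\mu(X_s)<\e.
\]
If the action is free, then its cost is $1+\bet(G)$.
\end{thrm}
\begin{proof}
The group $G$ is torsion-free, hence infinite. Identify $\Sigma$ with the basis $\{(s,1)\mid s\in\Sigma\}$ of $C_1$. Its image spans the $\cD(G)$-vector space $(C_1/Z_1)\otimes_{\bbQ G}\cD(G)$, so some subset $B\subseteq\Sigma$ gives a basis of this space. By Theorem~\ref{thrm-quoted}(i) and~\eqref{eq-dim-I}, we have $|B|=1+\bet(G)$.

Choose positive numbers $\e_s$, $s\in\Sigma\setminus B$, with sum less than $\e$. For each such $s$, apply Theorem~\ref{thrm-truncation} to $\cE=C_1$, $Z=Z_1$ and $j=(s,1)$. It gives a finite set $\Sigma_s\subseteq\Sigma$ and a Borel set $U_s$, which we take so small that $|\Sigma_s|\mu(U_s)<\e_s$. Put $X_b=X$ for $b\in B$, and
\[
X_t=\bigcup\{U_s\mid s\in\Sigma\setminus B,\ t\in\Sigma_s\}\qquad(t\in\Sigma\setminus B).
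\]
Then $\sum_{t\notin B}\mu(X_t)<\e$. For the resulting family $\Phi$, \eqref{eq-truncation} shows that $(s,1)\in Z_1+C_1(\Phi,x)$ for all $s\in\Sigma$ and $x\in X$. So $\Phi$ is a graphing by Lemma~\ref{lem-graphing}. The last assertion follows from~\eqref{eq-gaboriau}.
\end{proof}

\begin{cor}\label{cor-main}
Every non-trivial countable locally indicable group $G$ satisfies
\[
\cost(G)=1+\bet(G).
\]
This value is a positive integer or $\infty$, and it is the cost of some free action of $G$.
\end{cor}
\noindent Indeed, $G$ has a Conradian order, and Lemma~\ref{lem-adapted} provides a free action adapted to it. By~\eqref{eq-gaboriau}, no free action has smaller cost.

\begin{rem}\label{rem-percolation}
Let $G\ne1$ be locally indicable, $\Sigma$ a finite generating set and $\e>0$. Then the Cayley graph of $(G,\Sigma)$ has an invariant random connected spanning subgraph of expected degree less than $2+2\bet(G)+\e$.
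\end{rem}
\noindent For one can take the edges $(s,g)$ with $gx\in X_s$, where $x$ is a $\mu$-random point. The choice of the action matters here. For the Bernoulli shift of a non-abelian free group, there is a finite generating set whose subgraphings do not approximate the cost~\cite{BGV}.

Because Theorem~\ref{thrm-truncation} holds for arbitrary modules, it can also be applied to a normal subgroup. This allows torsion and non-integer costs.

\begin{thrm}\label{thrm-amenable}
Let $G$ be an infinite finitely generated group having a locally indicable normal subgroup $N$ such that $G/N$ is amenable. Then $\cost(G)=1+\bet(G)$.
\end{thrm}
\begin{proof}
Let $\pi:G\to A=G/N$ be the projection, and fix a lift $\tilde t\in G$ of each $t\in A$. Fix also a Conradian order on $N$, a finite generating set $\Sigma$ of $G$ and $\e>0$. Write $b=1+\bet(G)$.

By~\eqref{eq-closure} and~\eqref{eq-dim-I}, we have $\dim_G\overline{Z_1}=|\Sigma|-b$. By continuity of the dimension, there are $z_1,\dots,z_r\in Z_1$ whose translates span a closed subspace $V\subseteq\ell^2(\Sigma\times G)$ with
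\[
\dim_GV>|\Sigma|-b-\e.
\]
Let $P\subseteq A$ be a finite set which contains $\pi(g)$ for every edge $(s,g)$ occurring in some $z_k$.

For a finite set $T\subseteq A$, let $\partial T$ be the set of $t\in A$ such that $Pt$ meets both $T$ and its complement. Let $\cE_T$ be the span of the edges $(s,g)$ with $\pi(g)\in T$, and put $Z_T=Z_1\cap\cE_T$. Then $\cE_T$ is a free right $\bbQ N$-module with basis
\[
J_T=\{(s,\tilde t)\mid s\in\Sigma,\ t\in T\}.
\]
We estimate $\dim_N(\cE_T/Z_T)$.

Let $p_V$ and $p_T$ be the orthogonal projections onto $V$ and $\overline{\cE_T}$. The first commutes with $G$, and the second with $N$. So the positive contraction $p_Tp_Vp_T$ has $N$-trace
\[
\sum_{j\in J_T}\langle p_Vj,j\rangle=|T|\dim_GV.
\]
Its range lies in $p_TV$, whence $\dim_N\overline{p_TV}\ge|T|\dim_GV$. On the other hand, if $\pi(g)\notin\partial T$, then $p_T(z_kg)$ is either $0$ or the element $z_kg\in Z_T$. Therefore $p_TV$ lies in the Hilbert $N$-module generated by $Z_T$ and by the $r|\partial T|$ vectors $p_T(z_k\tilde t)$, $t\in\partial T$. Using~\eqref{eq-closure} for $N$, we obtain
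\[
\dim_N(\cE_T/Z_T)\le|\Sigma||T|-|T|\dim_GV+r|\partial T|\le(b+\e)|T|+r|\partial T|.
\]
By Theorem~\ref{thrm-quoted}(i), there is a subset $B_T\subseteq J_T$ which spans $(\cE_T/Z_T)\otimes_{\bbQ N}\cD(N)$ and satisfies
\begin{equation}\label{eq-BT}
|B_T|\le(b+\e)|T|+r|\partial T|.
\end{equation}

Take a free action of $A$ on $(Y,\nu)$. By the Ornstein--Weiss tower theorem (\cite{OW}, see also~\cite[Chapter 4]{KL}), there are finite sets $T_1,\dots,T_l\subseteq A$ and Borel sets $Y_1,\dots,Y_l\subseteq Y$ such that
\begin{enumerate}[(i)]
\item $r|\partial T_i|\le\e|T_i|$ for all $i$;
\item the sets $tY_i$, $1\le i\le l$, $t\in T_i$, are pairwise disjoint, and their union $Y_*$ has measure greater than $1-\e$.
\end{enumerate}
Let $X_0$ be the $G$-space of Lemma~\ref{lem-adapted}. The diagonal action of $G$ on $X=Y\times X_0$ is free, and its restriction to $N$ is adapted to the order.

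For each $i$, apply Theorem~\ref{thrm-truncation} to the group $N$, the data $\cE_{T_i}$, $Z_{T_i}$, $B_{T_i}$ and each of the finitely many $j\in J_{T_i}$. Taking the union of the resulting sets, we get a Borel set $U_i\subseteq X$ with $l|\Sigma||T_i|\mu(U_i)<\e$, such that for all $x\in X$
\begin{equation}\label{eq-tile}
J_{T_i}\subseteq Z_1+\spn_\bbQ\{jn\mid j\in J_{T_i},\ n\in N,\mbox{ and }j\in B_{T_i}\mbox{ or }nx\in U_i\}.
\end{equation}
For $s\in\Sigma$, let $X_s$ be the union of the following sets:
\begin{enumerate}[(a)]
\item $(Y\setminus Y_*)\times X_0$;
\item $tY_i\times X_0$, for all $i$ and $t$ with $(s,\tilde t)\in B_{T_i}$;
\item $\tilde tU_i$, for all $i$ and all $t\in T_i$.
\end{enumerate}
By~\eqref{eq-BT}, (i) and (ii), the family $\Phi=(X_s)$ satisfies
\[
\cost(\Phi)\le|\Sigma|\e+(b+2\e)\sum_i|T_i|\nu(Y_i)+\e\le b+(|\Sigma|+3)\e.
\]

It remains to check that $(s,1)\in Z_1+C_1(\Phi,x')$ for all $s\in\Sigma$ and $x'\in X$. This is clear if $x'$ lies in the set (a). Otherwise $x'=\tilde tx$ with $t\in T_i$ and $x\in Y_i\times X_0$. Since $N$ preserves $Y_i\times X_0$, all the edges $jn$ listed in~\eqref{eq-tile} belong to $C_1(\Phi,x)$, by (b) and (c). Thus $(s,\tilde t)\in Z_1+C_1(\Phi,x)$. Multiplying on the right by $\tilde t\m$ and using~\eqref{eq-translate}, we get the required membership.

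By Lemma~\ref{lem-graphing}, $\Phi$ is a graphing. As $\e$ was arbitrary, $\cost(G)\le b$, and~\eqref{eq-gaboriau} completes the proof.
\end{proof}

\begin{cor}\label{cor-examples}
The equality $\cost(G)=1+\bet(G)$ holds for every infinite finitely generated group which is virtually locally indicable. In particular, it holds for the infinite finitely generated groups in each of the following classes:
\begin{enumerate}[(i)]
\item bi-orderable groups;
\item Coxeter groups;
\item hyperbolic groups acting properly and cocompactly on $\mathrm{CAT}(0)$ cube complexes, including finitely presented $C'(1/6)$ groups;
\item one-relator groups.
\end{enumerate}
\end{cor}
\noindent Indeed, the first assertion is the case of Theorem~\ref{thrm-amenable} in which $G/N$ is finite. A bi-invariant order is Conradian, which gives (i). Right-angled Artin groups are bi-orderable, and the groups in (ii) and (iii) virtually embed in them, by~\cite{HW}, \cite{Agol2} and~\cite{Wise1}. A torsion-free one-relator group is locally indicable~\cite{Brodskii,Howie}, and one with torsion virtually embeds in a right-angled Artin group~\cite{Wise2}. Item (iv) is the equality of~\cite{PW}.

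\section{Some remarks on the rank gradient}\label{sec-gradient}

Let $G$ be an infinite finitely generated residually finite group, and write $d(\Lambda)$ for the least number of generators of a group $\Lambda$. The {\it absolute rank gradient} of $G$ is
\[
\RG(G)=\inf_\Lambda\frac{d(\Lambda)-1}{[G:\Lambda]},
\]
where $\Lambda$ runs over the subgroups of finite index (see~\cite{Lackenby} and~\cite{AN}). By Schreier's formula, the ratio does not increase when $\Lambda$ is replaced by a smaller subgroup. So $\RG(G)$ is its limit along any cofinal chain of normal subgroups of finite index. For such a chain, the theorem of M.~Ab\'ert and N.~Nikolov~\cite[Theorem 1]{AN} says that
\begin{equation}\label{eq-AN}
\RG(G)=\cost(G\curvearrowright\widehat G)-1,
\end{equation}
where $G$ acts on its profinite completion by left translations. This action is free, so Theorem~\ref{thrm-main} computes $\RG(G)$ whenever it is adapted to some Conradian order.

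Recall that a group is {\it LERF} if its finitely generated subgroups are closed in the profinite topology. A group $G$ is {\it RFRS}~\cite{Agol1} if it has a chain $G=G_0\ge G_1\ge\dots$ of normal subgroups of finite index with trivial intersection, such that the kernel $K_i$ of $G_i\to H_1(G_i,\bbQ)$ is contained in $G_{i+1}$ for each $i$.

\begin{lem}\label{lem-profinite}
Let $G$ be a finitely generated group which is either RFRS, or locally indicable and LERF. Then $G$ has a Conradian order to which its action on $\widehat G$ is adapted.
\end{lem}
\begin{proof}
It suffices to find a Conradian order such that, for each admissible pair $(H,\chi)$ and each $m\ge1$, some normal subgroup $\Lambda$ of finite index in $G$ satisfies
\begin{equation}\label{eq-separate}
\chi(H\cap\Lambda)\subseteq m\bbZ.
\end{equation}
For then $H$ acts on $G/\Lambda$ with all stabilizers equal to $H\cap\Lambda$. So a map $\rho$ satisfying~\eqref{eq-rho} can be defined on each $H$-orbit separately, and pulled back to $\widehat G$.

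Suppose that $G$ is LERF, and take any Conradian order. The subgroup $H_m=\chi\m(m\bbZ)$ has finite index in $H$, so it is finitely generated, and hence closed. Choose $\Lambda$ such that $H_m\Lambda$ contains none of the representatives of the $m-1$ other cosets of $H_m$ in $H$. Then $H\cap\Lambda\subseteq H_m$, which is~\eqref{eq-separate}.

Suppose now that $G$ is RFRS, and put $K_{-1}=G$. The $K_i$ form a decreasing sequence of normal subgroups with trivial intersection. Each $K_{i-1}/K_i$ is contained in the finitely generated free abelian group $G_i/K_i$, so we may fix an embedding of it in $\bbR$. Declare $g\in K_{i-1}\setminus K_i$ to be positive if its image in $\bbR$ is positive. This defines a left-invariant order whose convex subgroups are the $K_i$ and the trivial group. Its convex jumps are the pairs $K_i\subsetneq K_{i-1}$, so it is Conradian.

If $(H,\chi)$ is admissible, then $\chi$ factors through the image of $H$ in some $G/K_i$. This quotient is finitely generated and virtually abelian, hence LERF. The argument of the previous case, applied in $G/K_i$, gives~\eqref{eq-separate}.
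\end{proof}

\begin{thrm}\label{thrm-gradient}
Let $G$ be an infinite finitely generated group with a subgroup of finite index which is either RFRS, or locally indicable and LERF. Then
\[
\RG(G)=\bet(G).
\]
\end{thrm}
\begin{proof}
Both sides are multiplied by $[G:\Lambda]$ when $G$ is replaced by a subgroup $\Lambda$ of finite index. So we may assume that Lemma~\ref{lem-profinite} applies to $G$. Then the action on $\widehat G$ has cost $1+\bet(G)$ by Theorem~\ref{thrm-main}, and the result follows from~\eqref{eq-AN}.
\end{proof}

For virtually RFRS groups with $\bet(G)=0$, this equality is also a consequence of the fibering theorem of~\cite{Kielak}.

\begin{cor}\label{cor-special}
If $G$ is an infinite finitely generated group which virtually embeds in a finitely generated right-angled Artin group, then $\RG(G)=\bet(G)$. This applies to the groups in items (ii) and (iii) of Corollary~\ref{cor-examples}.
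\end{cor}
\noindent Indeed, such a group is virtually RFRS by~\cite{Agol1}.

\end{document}
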